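# Quantum cohomology and fixed points: semisimplicity, convergence, and Gamma conjecture II in K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbb C^*$ act on a smooth projective variety $X$. We prove that, after an extension of scalars, the ordinary (non-equivariant) big quantum cohomology of $X$ is the product of those of the fixed components. If the fixed points are isolated, we prove that it is convergent and generically semisimple, and that its asymptotic flat sections are the Gamma classes of an exceptional basis of $K_0(X)$.

## 1. Introduction

Dubrovin's conjecture [Du] has three parts. The first says that the big quantum cohomology of $X$ is generically semisimple exactly when $D^b(X)$ has a full exceptional collection. The other two compute the Stokes matrix and the central connection matrix from the classes of such a collection. Gamma conjecture II [GGI] is their precise form. Galkin, Mellit and Smirnov [GMS] showed, using $IG(2,6)$, that big quantum cohomology is really needed here.

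The best previous results known to me are the following.

* **Semisimplicity** is known for toric varieties [I1] and for coadjoint varieties (see [PS]). Li, Liu, Yu and Zhang [LLYZ] recently proved it for all $G/P$ by mirror symmetry. With [SK], this gives the first part of the conjecture for $G/P$. There are also decomposition theorems for projective bundles and blowups [IK, I4].
* **Convergence** is known for toric varieties and for $G/P$ [I1, LLYZ]. It was recently extended to torus actions whose fixed points *and* one-dimensional orbits are isolated [Mi, Loc].
* **Gamma conjecture II** is known for special families, including Grassmannians, toric Fano manifolds, quadrics and del Pezzo surfaces (see [GGI, HKLS] and references there). For general $G/P$, I know of no earlier proof that the Stokes matrix is a Gram matrix of the Euler form.

Throughout, $X$ is a smooth complex projective variety of dimension $n$, $T=\mathbb C^*$, and cohomology means even cohomology. Let $k_X$ be the field generated over $\mathbb C$ by the structure constants of the big quantum product. Let $QH(X)$ be the resulting finite-dimensional $k_X$-algebra. *Generically semisimple* means that this algebra is semisimple.

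**Theorem A.** *Let $T$ act on $X$, and let $F$ run over the components of $X^T$. There are a field $\mathbb K$ and $\mathbb C$-embeddings of $k_X$ and of all $k_F$ into $\mathbb K$ such that*
$$QH(X)\otimes\mathbb K\ \cong\ \prod_F QH(F)\otimes\mathbb K .$$
*In particular, $X$ has generically semisimple quantum cohomology if and only if every $F$ does.*

**Theorem B.** *If a torus acts on $X$ with finitely many fixed points, then the big quantum cohomology of $X$ converges near the large radius limit and is generically semisimple.*

For $E\in K_0(X)$, let
$$\mathfrak s(E)=(2\pi)^{-n/2}\,L\,z^{-\mu}z^{c_1(X)}\Big(\widehat\Gamma_X\cup\sum_k(2\pi i)^k\mathrm{ch}_k(E)\Big)$$
be the flat section of the quantum connection given by the Gamma integral structure [I2, GGI]. The fundamental solution $L$ and the grading operator $\mu$ are recalled below.

**Theorem C.** *Let $X$ be as in Theorem B. Take a point of the domain of convergence and a phase $\vartheta$ such that the eigenvalues of multiplication by the Euler field satisfy*
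$$\operatorname{Im}(e^{-i\vartheta}v_1)>\dots>\operatorname{Im}(e^{-i\vartheta}v_N).$$
*Let $\Psi_j$ be the corresponding normalized idempotents. Then $K_0(X)$ has a $\mathbb Z$-basis $E_1,\dots,E_N$ such that:*

1. *$\chi(E_j,E_j)=1$, and $\chi(E_j,E_l)=0$ for $j>l$;*
2. *for some $\eta>0$, $e^{v_j/z}\mathfrak s(E_j)\to\Psi_j$ as $z\to0$ in the sector $|\arg z-\vartheta|<\pi/2+\eta$.*

Thus the Stokes matrix is $(\chi(E_j,E_l))$, and the central connection matrix is given by the Gamma classes of the $E_j$. This is Gamma conjecture II at the level of $K_0$. I do **not** prove that the $E_j$ are represented by a full exceptional collection.

No Fano hypothesis is needed. Theorems B and C cover all $G/P$, smooth projective spherical varieties, smooth Schubert varieties, regular semisimple Hessenberg varieties, and Hilbert schemes of points on toric surfaces. By the theorem of Givental and Teleman [G2, Te], Theorem B gives the **Virasoro conjecture in all genera** for every $X$ to which it applies. With the exceptional collections of [KS], it also gives the first part of Dubrovin's conjecture for these Hilbert schemes.

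**Method.** Equivariant quantum cohomology splits by localization when the equivariant parameter $\lambda$ is nonzero. The problem is to reach $\lambda=0$. For Theorem A we show that the logarithm of the Seidel element generates a flow which trivializes the dependence on $\lambda$. For Theorems B and C we show that the Gamma class cancels all poles of the equivariant fundamental solution away from $z=0$.

Several ideas come from earlier work. Seidel elements are used as vector fields in [I3]. Section 4 adapts Givental's graph space argument [G1]. The basis in Lemma 4 is modelled on K-theoretic stable envelopes [Ok]. Equivariant Stokes bases for projective spaces were studied in [CV].

## 2. Standard inputs

Choose a homogeneous $\mathbb C[\lambda]$-basis $\phi_1,\dots,\phi_N$ of $H_T(X)$. Put $\tau=\sum t_a\phi_a$ and $\partial_a=\partial/\partial t_a$. Choose linearized ample line bundles whose equivariant classes $\omega_1,\dots,\omega_\rho$ project to a basis of $NS(X)_{\mathbb Q}$. Put $Q^d=\prod Q_k^{\omega_k\cdot d}$.

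Let $C_a$ be the matrix of equivariant big quantum multiplication by $\phi_a$. Its entries lie in $\mathbb C[\lambda][[Q,t]]$, and $\partial_aC_b=\partial_bC_a$. We use complex degrees:
$$\deg\lambda=\deg z=1,\qquad \deg t_a=1-\deg\phi_a,\qquad \deg Q^d=c_1\cdot d .$$

**(I) Fundamental solution** ([G1], [I3, §2]). Define $M$ by
$$(M\alpha,\beta)=(\alpha,\beta)+\sum_{(d,k)\ne(0,0)}\frac{Q^d}{k!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\beta}{z-\psi}\Big\rangle^T_{0,k+2,d}.$$
Its coefficients are rational in $(\lambda,z)$. The inverse $L=M^{-1}$ is the adjoint of $M(-z)$. It is homogeneous of degree zero and satisfies
$$z\partial_aL=-C_aL,\qquad zQ_k\partial_{Q_k}L=-(\omega_k\star)L+L\,\omega_k. \tag{1}$$
Moreover $L=1+O(1/z)$ and $L1=1-\tau/z+O(z^{-2})$.

**(II) Shift operator** ([I3, §3]). There is a matrix $S=S_0+zS_1+\cdots$ over $\mathbb C[\lambda,z][[Q,t]]$ such that $Se^{-z\partial_\lambda}$ commutes with every $z\partial_a+C_a$. Its product with the corresponding operator for the inverse action is a monomial in $Q$. So $S_0$ is invertible once the $Q_k$ are inverted.

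**(III) Localization and quantum Riemann–Roch** ([I4, §4], [CG]). Let $F$ be a fixed component, with normal bundle $\bigoplus_w N_w$ split by weights. After Laurent expansion at $z=0$,
$$(M1)|_F=\Delta_F\,M_F(\sigma_F)\,\xi_F. \tag{2}$$
The terms are as follows.

* $M_F$ is the non-equivariant operator of $F$. The Novikov monomial of a class $d$ in $F$ is replaced by $Q^{d}\prod_w(w\lambda)^{-c_1(N_w)\cdot d}$.
* $\Delta_F$ is $e^{\delta_F/z}$ times a unit of $H(F)\otimes\mathbb C(\lambda)[[z]]$, with $\delta_F\in H^{\ge4}(F)\otimes\mathbb C(\lambda)$.
* $\sigma_F\in H(F)\otimes\mathbb C(\lambda)[[Q,t]]$, and $\sigma_F\equiv\tau|_F-\delta_F \pmod Q$.
* $\xi_F\in H(F)\otimes\mathbb C(\lambda)[[z]][[Q,t]]$ is a unit modulo $Q$.

In other words, the restricted $J$-function lies on the twisted Givental cone of $F$, which is $\Delta_F$ times the untwisted cone.

## 3. Proof of Theorem A

We compare the equivariant algebra with each side.

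### 3.1. Comparison with $X$

Let $K$ be an algebraic closure of $\operatorname{Frac}\mathbb C[[Q,t]]$, and let $\mathcal R=K[[s_1,\dots,s_N,\lambda]]$. The Taylor expansion $t\mapsto t+s$ embeds $\mathbb C[\lambda][[Q,t]]$ in $\mathcal R$. In this subsection $\partial_a=\partial/\partial s_a$.

View the equivariant algebra as $\mathcal A=\bigoplus_a\mathcal R\,C_a\subset\mathrm{Mat}_N(\mathcal R)$. This is the regular representation, so $\mathcal A$ is its own centralizer.

By (II), $z\partial_aS+C_a(\lambda)S=S\,C_a(\lambda-z)$. The coefficient of $z^0$ shows that $S_0$ is a unit of $\mathcal A$. The coefficient of $z^1$ gives
$$\partial_aS_0+[C_a,S_1]=-S_0\,\partial_\lambda C_a. \tag{3}$$

Consider the $\mathcal A$-bimodule
$$\mathcal N=\mathrm{Mat}_N(\mathcal R)^N\big/\{([C_a,D])_a: D\in\mathrm{Mat}_N(\mathcal R)\}$$
and the $K$-linear derivation $\delta:\mathcal A\to\mathcal N$, $\delta(x)=(\partial_ax)_a$. For $x=\sum x_bC_b$, write $\partial_x=\sum x_b\partial_b$. Then
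$$\partial_ax=\sum_b(\partial_ax_b)C_b+\partial_xC_a. \tag{4}$$
For $x'\in\mathcal A$, differentiating $[x',C_a]=0$ gives
$$[x',\partial_ax]=[x',\partial_xC_a]=[C_a,\partial_xx'].$$
Hence $x'\delta(x)=\delta(x)x'$ in $\mathcal N$, and $\delta$ obeys the rules of commutative calculus. In particular it kills idempotents. It is also continuous, and $\mathcal N$ is complete and separated, being a finite $\mathcal R$-module.

The ring $\mathcal A$ is a product of complete local rings with residue field $K$. So $S_0=c\exp(\ell)$, where $c$ is a $K$-linear combination of idempotents and $\ell=\sum\ell_bC_b$ is topologically nilpotent. Therefore $\delta(S_0)=S_0\delta(\ell)$. By (3), there is a matrix $D$ with
$$\partial_\lambda C_a+\partial_a\ell=[C_a,D]\quad\text{for all }a.$$

Put $V=\partial_\lambda+\partial_\ell+\operatorname{ad}D$, a derivation of $\mathrm{Mat}_N(\mathcal R)$. By (4), $V(C_a)=-\sum_b(\partial_a\ell_b)C_b$. Thus $V$ preserves $\mathcal A$ and $\mathcal R$, and $V(\lambda)=1$. It follows that
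$$x\longmapsto\sum_{k\ge0}\frac{(-\lambda)^k}{k!}V^k(x)$$
is a ring endomorphism of $\mathcal A$ which preserves $\mathcal R$, kills $\lambda$, and is the identity modulo $\lambda$. It induces an embedding $K[[s]]\to\mathcal R$ and a homomorphism of $\mathcal R$-algebras
$$(\mathcal A/\lambda\mathcal A)\otimes_{K[[s]]}\mathcal R\longrightarrow\mathcal A .$$
This map of free modules is the identity modulo $\lambda$, so it is an isomorphism. Hence over $\mathbb K_1=\operatorname{Frac}\mathcal R$ the equivariant algebra is a scalar extension of $QH(X)$.

### 3.2. Comparison with the fixed locus

Put $\nabla_a=z\partial_a+(\partial_a\sigma_F)\star$, using the product of $F$ at $\sigma_F$. Write $\phi_a\star\phi_b=\sum c_{ab}^e\phi_e$. Differentiating (2) twice gives $\nabla_a\nabla_b\xi_F=\sum c^e_{ab}\nabla_e\xi_F$. Set $z=0$ and cancel the unit $\xi_F$. We find that
$$\phi_a\longmapsto(\partial_a\sigma_F)_F \tag{5}$$
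is multiplicative. Modulo $Q$ it is restriction to $X^T$, so it is an isomorphism over $\mathbb C(\lambda)[[Q,t]]$. For the same reason, $Q$ and the components of all $\sigma_F+\delta_F$ are formal coordinates on this ring.

We check that the substitution defines an embedding of $k_F$. By the divisor and dimension axioms, a polynomial in the structure constants of $F$ has the form
$$\sum_dQ_F^d\,e^{s'\cdot d}P_d(s''),$$
where $s'\in H^2(F)$, $s''\in H^{\ge4}(F)$, and the $P_d$ are polynomials. After substitution, each power of $Q$ receives finitely many terms. Distinct exponentials $e^{s'\cdot d}$ are linearly independent over polynomials. So a nonzero series stays nonzero.

Thus over $\mathbb K_2=\operatorname{Frac}\mathbb C(\lambda)[[Q,t]]$ the equivariant algebra is $\prod_FQH(F)\otimes\mathbb K_2$. Take for $\mathbb K$ a common extension of $\mathbb K_1$ and $\mathbb K_2$ over $\operatorname{Frac}\mathbb C[\lambda][[Q,t]]$. In characteristic zero, semisimplicity is preserved and reflected by field extension. ∎

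## 4. Cancellation of poles

From now on the fixed points are isolated. Passing to a generic one-parameter subgroup, we assume the torus is $T$. Products over $w$ run over the tangent weights at the fixed point in question.

Let $m>0$ be a common multiple of all tangent weights. Write $\omega|_p=\omega(p)\lambda$. Replacing the line bundles by powers, assume $\omega(p)\in m\mathbb Z^\rho$. Take the $\omega_k$ as the basis elements of degree one. Put
$$\nu=\lambda/z,\qquad y=e^{2\pi i\nu}.$$
The weight of a one-dimensional orbit divides a tangent weight. So by virtual localization the coefficients of $L$ have poles only at $z=0$ and at nonzero $\nu\in\frac1m\mathbb Z$.

### 4.1. Equivariant K-theory

Let $B_p^\pm$ be the structure sheaf of the closure of the Białynicki-Birula cell at $p$ tangent to the weights of sign $\pm$. Each family is a $\mathbb Z[y^{\pm1}]$-basis of $K_T(X)$ and gives a basis of $K_0(X)$ at $y=1$ [ChG, §5.5]. We have
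$$B_p^\pm|_p=D_p^\pm:=\prod_{\pm w<0}(1-y^{-w}).$$
If $q\ne p$ and $B_p^\pm|_q\ne0$, then $q$ lies in the closure of the cell. By ampleness, all components of $\pm(\omega(p)-\omega(q))$ are then positive.

The equivariant Euler form is
$$\chi_T(E,E')=\sum_p\frac{E|_p(y^{-1})\,E'|_p(y)}{D_p^+D_p^-}. \tag{6}$$
Its determinant is a unit of $\mathbb Z[y^{\pm1}]$. Indeed, in the basis $B^+$ it equals $\prod_pD_p^+(y^{-1})/D_p^-(y)$. The products $\prod D_p^+$ and $\prod D_p^-$ differ by a unit, because both families are bases.

Define $f_E$ by
$$f_E|_p=(z/2\pi)^{n/2}\,E|_p(y)\prod_wz^{w\nu}\,\Gamma(1+w\nu),$$
and put
$$\mathfrak s(E)=L\,Q^{-\nu\omega}f_E ,$$
where $Q^{-\nu\omega}$ acts on the $p$-component by $Q^{-\nu\omega(p)}$.

The class $f_E$ is an equivariant characteristic class. So it is holomorphic near $\nu=0$ in the basis $\phi_a$. At $\lambda=0$ we recover the section of §1 at the point $\tau+\sum\omega_k\log Q_k$.

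### 4.2. The key lemma

Fix $r\in\frac1m\mathbb Z$ and put $\varepsilon=\nu-r$. Write $Q^{-\nu\omega}=Q^{-r\omega}e^{-\varepsilon\,\omega\cdot\log Q}$, and treat the $\log Q_k$ as independent complex parameters.

**Lemma 1.** *Every coefficient of $\mathfrak s(E)$, as a Laurent series in $(Q,t)$, is holomorphic along $\lambda=rz$, $z\neq0$.*

*Proof.* By (1) we may set $t=0$. Write $r=r_1/r_2$ with $r_2\ge2$, not necessarily in lowest terms. Consider the smooth proper Deligne–Mumford stack
$$\mathcal X=\big[(X\times(\mathbb C^2\setminus0))/\mathbb C^*\big],\qquad s\cdot(x,x_0,x_1)=(s^{-r_1}x,\ sx_0,\ s^{r_2}x_1).$$
It is an $X$-bundle over $\mathbb P(1,r_2)$. The fibre over $0=\{x_1=0\}$ is $X$. The fibre over the orbifold point $\infty$ is $[X/\mu_{r_2}]$.

Let $\widehat T=T\times\mathbb C^*$ act, with the second factor scaling $x_1$ with weight $-z$. On the fibre over $\infty$, $\widehat T$ acts through $\lambda-rz$. So the subtorus $A$ defined by $\lambda=rz$ acts trivially on that fibre. It acts nontrivially on the base.

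Consider genus-zero twisted stable maps [AGV] of degree one over the base, with two markings. The first is ordinary. The second lies in the twisted sector determined by a section at $\infty$. The coarse space of this sector is $Y=X^{e^{2\pi ir}}$. For $\alpha\in H_T(X)$ and $\gamma\in H_T(Y)$, consider the integrand
$$\mathrm{ev}_1^*(\iota_{0*}\alpha)\,\mathrm{ev}_2^*\gamma,$$
where $\iota_0$ is the inclusion of the fibre over $0$.

Let $\mathcal Z$ be the locus of $A$-fixed maps with no vertical component over $\infty$. On $\mathcal Z$ the cotangent line at the second marking has nonzero $A$-weight. At any other $A$-fixed map this weight is zero, since the marking then lies on a vertical component on which $A$ acts trivially. So $\mathcal Z$ is open and closed in the $A$-fixed locus. In particular it is proper in each degree.

Its virtual normal bundle has nonzero $A$-weights. Therefore its $\widehat T$-equivariant localization contribution [GP] is regular along $\lambda=rz$.

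We compute this contribution by localizing further to $\widehat T$. A fixed map consists of the constant section at some $p\in X^T$ and a $T$-fixed tree in the fibre over $0$. A weight $w$ at $p$ gives a line bundle of degree $-wr$ on the section. Hence the section has $\omega$-degree $-r\omega(p)$, and $R\Gamma$ of its vertical tangent bundle has Euler class
$$e_p=\prod_w\frac{\prod_{c\le\lfloor-wr\rfloor}(w\lambda+cz)}{\prod_{c\le-1}(w\lambda+cz)}=\prod_wz^{1+\lfloor-wr\rfloor}\,\frac{\Gamma(1+\lfloor-wr\rfloor+w\nu)}{\Gamma(w\nu)}.$$

A tree of degree $d\ne0$ contributes $Q^d\langle\alpha,[p]/(-z-\psi)\rangle_{0,2,d}$. The denominator comes from smoothing the node. The weight $-z$ for moving the node along the base cancels the factor $-z$ in $\iota_0^*\iota_{0*}\alpha$. The empty tree contributes $\alpha|_p$. These terms sum to $(M(-z)\alpha)|_p$. So every coefficient of
$$\sum_pQ^{-r\omega(p)}\,(M(-z)\alpha)|_p\ \frac{\gamma|_p(\varepsilon)}{e_p} \tag{7}$$
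is regular at $\varepsilon=0$. Here we used homogeneity to replace the argument $\lambda-rz$ of $\gamma|_p$ by $\varepsilon$.

Since $L$ is adjoint to $M(-z)$, the pairing $(\alpha,\mathfrak s(E))$ equals (7) with
$$\gamma|_p(\varepsilon)=(z/2\pi)^{n/2}e^{-\varepsilon\,\omega(p)\cdot\log Q}\,E|_p\big(e^{2\pi i(r+\varepsilon)}\big)\prod_wz^{w\varepsilon-\langle-wr\rangle}\,\Gamma\big(1-\langle-wr\rangle+w\varepsilon\big),$$
where $\langle\cdot\rangle\in[0,1)$ is the fractional part.

This expression is regular at $\varepsilon=0$. It is built from $\omega|_Y$ and from characteristic classes of the eigenbundles of $e^{2\pi ir}$ on $TX|_Y$ and $E|_Y$. So each term of its Taylor series in $\varepsilon$ comes from $H_T(Y)$, with coefficients holomorphic in $\log z$. Only finitely many Taylor terms affect the polar part of a given coefficient of (7). This proves the lemma. ∎

## 5. Proof of Theorem B

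Semisimplicity follows from Theorem A. It remains to prove convergence.

Set $\lambda=1$ and use the fixed point basis. Put $U=\operatorname{diag}(\sigma_p)$ and $W=Le^{\nu U}$. By (2) and its $t$-derivatives, $e^{-\nu U}M$ is an invertible matrix over $\mathbb C[[z]][[Q,t]]$. So the coefficients of $W$ are rational functions of $\nu$ that are regular at $\infty$. Also $W(0)=1$.

Define unitriangular matrices
$$P^\pm_{qp}(\nu)=f_{B_p^\pm}|_q\big/f_{B_p^\pm}|_p .$$
For $\pm\operatorname{Re}\nu>0$ the denominator is holomorphic and nonzero, since the zeros of $D_p^\pm$ exactly cancel the poles of the Gamma factors. For nonzero $r\in\frac1m\mathbb Z$ of sign $\pm$, put
$$1+R_r=e^{-\nu U}Q^{-r\omega}P^\pm Q^{r\omega}e^{\nu U}.$$
By Lemma 1, $W(1+R_r)$ is regular at $r$. Write $\operatorname{Pr}_r$ for the principal part at $r$. Partial fractions give
$$W(\nu)=1-\sum_{r\ne0}\big[\operatorname{Pr}_r(WR_r)(\nu)-\operatorname{Pr}_r(WR_r)(0)\big]. \tag{8}$$
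Each $R_r$ vanishes to order at least $m|r|$ in $Q$. So (8) determines the formal series $W$ from $U$.

Now regard the entries of $U$ as independent complex variables in the unit disc. Let $\mathcal C_r$ be the circle $|\nu-r|=1/(4m)$. On these circles $P^\pm$ grows at most exponentially in $|r|$. This follows from Stirling's formula and the reflection formula, because the factor $z^{w\nu}=\nu^{-w\nu}$ cancels the factorial growth. Hence
$$\sup_{\mathcal C_r}\|R_r\|\le(C|Q|)^{m|r|}.$$

Consider (8) in the Banach space of bounded sequences $(W|_{\mathcal C_r})_r$ of $L^2$ functions. On $\mathcal C_r$, the operator $\operatorname{Pr}_r$ is a Fourier projection. On the other circles and at $0$, it is a uniformly bounded Cauchy integral. So the linear operator in (8) has norm $O(|Q|)$.

For small $Q$ there is therefore a unique solution $W^{\rm an}(U,Q;\nu)$, holomorphic in $(U,Q)$. By (8),
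$$W^{\rm an}=1+O(|Q|)\quad\text{uniformly outside the discs }|\nu-r|<1/(3m). \tag{9}$$
Formal uniqueness gives $W=W^{\rm an}(U(Q,t),Q;\nu)$.

Write $L=1-\nu L_1+O(\nu^2)$. Then $L_1=U-\partial_\nu W^{\rm an}|_{\nu=0}$. By (I), $\tau=L_1(1)$ and $C_a=\partial_aL_1$. The first identity expresses $\tau$ as a holomorphic function of $(U,Q)$, equal to $(\sigma_p)_p$ at $Q=0$. By the inverse function theorem $U(Q,t)$ converges. Hence so do $L_1$ and the $C_a$.

Finally, by homogeneity each coefficient of $C_a$ in the basis $\phi_b$ is a monomial $c\lambda^k$ with $k\ge0$. So absolute convergence at $\lambda=1$ implies it for $|\lambda|\le1$, and in particular at $\lambda=0$. ∎

## 6. Asymptotics for $\lambda\ne0$

### 6.1. Setup

By homogeneity, the $C_a$ converge for $|\lambda|<2$, small $Q$, and $t$ in a small polydisc $\mathbb D$. Fix $Q_1=\dots=Q_\rho=e^{-\Lambda}$ with $\Lambda$ real and large.

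The series $L$ converges locally uniformly away from its poles, because it is a formal solution of the regular singular system (1). By Lemma 1 and the maximum principle, $\mathfrak s(E)$ is then holomorphic for $t\in\mathbb D$, $|\lambda|<2$ and all $\log z$.

Put $\mathsf E=c_1^T(X)+\sum(1-\deg\phi_a)t_a\phi_a$ and $\mu\phi_a=(\deg\phi_a-n/2)\phi_a$. In the basis $\phi_a$ we have $(z\partial_z+\lambda\partial_\lambda+\mu)f_E=z^{-1}c_1^Tf_E$. Together with (1) and homogeneity, this gives
$$z\partial_a\mathfrak s=-C_a\mathfrak s,\qquad(z\partial_z+\lambda\partial_\lambda)\mathfrak s=(z^{-1}\mathsf E\star-\mu)\mathfrak s. \tag{10}$$
The identity $\Gamma(1+x)\Gamma(1-x)=\pi x/\sin\pi x$, with (I) and (6), gives
$$\big(\mathfrak s(E)(e^{-\pi i}z),\ \mathfrak s(E')(z)\big)=\chi_T(E,E'). \tag{11}$$

Near $\lambda=1$ define
$$u_p=\sigma_p/\lambda+\omega(p)\cdot\log Q-\sum_ww\,(\log(w\lambda)-1),$$
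with $\arg w=-\pi$ for $w<0$. By (5), the characters of the algebra are $\phi_a\mapsto\phi_a(p):=\partial_a\sigma_p$. By homogeneity and the divisor equation, the value of this character on $\mathsf E$ is $v_p=(1-\lambda\partial_\lambda)\sigma_p+c_1^T|_p$. Hence
$$du_p=\lambda^{-1}\sum_a\phi_a(p)\,dt_a-\lambda^{-2}v_p\,d\lambda. \tag{12}$$

The semisimple locus in $\mathbb D\times\{\log\lambda:|\lambda|<2\}$ is the complement of a proper analytic subset, so it is connected. Let $\mathcal B$ be its universal cover. The characters extend to $\mathcal B$, and the form (12) stays closed. So we obtain holomorphic functions $u_1,\dots,u_N$ on $\mathcal B$ with independent differentials.

Let $E_1,\dots,E_N$ be a basis of $K_T(X)$. For $x\in\mathcal B$, let $\Phi(x,\nu)$ be the matrix with columns $e^{u_j\nu}\mathfrak s(E_j)$, where $z=\lambda/\nu$. Write
$$\chi_T(E_j,E_l)=\sum_kc_{jlk}y^k,\qquad Z_{jlk}=u_l-u_j+2\pi ik .$$
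If $g$ is the matrix of the Poincaré pairing, (11) reads
$$\Phi(e^{\pi i}\nu)^{\mathsf t}\,g\,\Phi(\nu)=G(\nu),\qquad G_{jl}(\nu)=\sum_kc_{jlk}e^{Z_{jlk}\nu}. \tag{13}$$
Since $\chi_T$ is unimodular, $\Phi$ is invertible everywhere.

For $|\theta|<\pi/2$, let $H_\theta=\{|\arg\nu-\theta|\le\pi/2,\ |\nu|\ge1\}$. Let $\ell_\theta$ be its boundary ray $\arg\nu=\theta-\pi/2$.

The *walls* in $\mathcal B\times(-\pi/2,\pi/2)$ are the hypersurfaces $\operatorname{Im}(e^{i\theta}Z_{jlk})=0$ with $j\ne l$. They are smooth and locally finite, and distinct walls meet in codimension two. The components of their complement are the *chambers*.

Call the basis **good** at a point $(x,\theta)$ of a chamber if:

* **(G1)** $G(\nu)\to1$ as $\nu\to\infty$ along $\ell_\theta$;
* **(G2)** $\Phi$ and $\Phi^{-1}$ are bounded on $H_\theta$.

On $\ell_\theta$ we have $|e^{Z\nu}|=e^{|\nu|\operatorname{Im}(e^{i\theta}Z)}$, and different $k$ give different rates. So (G1) says that $c_{jj0}=1$ and that $\operatorname{Im}(e^{i\theta}Z_{jlk})<0$ for every other nonzero $c_{jlk}$. This condition depends only on the chamber.

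We will show that every chamber has a good basis.

### 6.2. Propagation

**Lemma 2.** *A basis that is good on a nonempty open subset of a chamber is good on the whole chamber.*

*Proof.* First fix $x$ and vary $\theta$ within the chamber. By (G1), $G^{\pm1}$ is bounded on the sector swept out by $\ell_\theta$. So (13) transfers bounds between $\Phi(\nu)^{\pm1}$ and $\Phi(e^{\pi i}\nu)^{\mp1}$, and (G2) persists.

Now let $(x_0,\theta_0)$ be a point of the chamber in the closure of the interior of the good set. Choose a ball $\mathcal U$ about $x_0$ and $\eta>0$ with $\mathcal U\times[\theta_0-\eta,\theta_0+\eta]$ relatively compact in the chamber. Then $G=1+O(e^{-c|\nu|})$ for some $c>0$, uniformly for $x\in\mathcal U$ and $\nu$ within angle $\eta$ of $\ell_{\theta_0}$.

By (10), at fixed $\nu$ the matrix $\Phi$ satisfies a linear differential equation in $x$ with coefficients $O(|\nu|)$. Shrink $\mathcal U$ and apply Gronwall's inequality, starting from a good point. This gives
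$$\Phi^{\pm1}=O(e^{c|\nu|/2})\qquad(x\in\mathcal U,\ |\arg\nu-\theta_0|\le\pi/2+\eta).$$

Put $\Xi_+=\Phi$ on this sector, and $\Xi_-(\nu)=g^{-1}\Phi(e^{\pi i}\nu)^{-\mathsf t}$ on the opposite sector. By (13), $\Xi_+-\Xi_-=O(e^{-c|\nu|/2})$ on both overlaps.

Take the Cauchy integrals of this difference along the two boundary rays of $H_{\theta_0}$. They give bounded holomorphic functions $I_\pm$ on slightly smaller sectors, for $|\nu|>2$, with $I_+-I_-=\Xi_+-\Xi_-$. These are holomorphic in $x$.

So the $\Xi_\pm-I_\pm$ glue to a holomorphic function on $\mathcal U\times\{|\nu|>2\}$. Its Laurent coefficients of positive degree vanish on an open set of good $x$, hence on all of $\mathcal U$. Thus $\Xi_\pm$ are bounded for every $x\in\mathcal U$, which is (G2). The interior of the good set is therefore closed in the chamber. ∎

**Lemma 3.** *If one chamber has a good basis, then every chamber does.*

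*Proof.* It suffices to cross a wall at a point $(x,\theta_0)$ that lies on no other wall and has $Z=Z_{jlk}\ne0$. Such a wall can be crossed by varying $\theta$.

Label it so that $\operatorname{Im}(e^{i\theta}Z)<0$ on the side with a good basis. Put $c=c_{jlk}\in\mathbb Z$ and $J(\nu)=1+ce^{Z\nu}\mathbf e_{jl}$, where $\mathbf e_{jl}$ is a matrix unit. In a thin sector about $\ell_{\theta_0}$, both $GJ^{-1}$ and $J^{-1}G$ are exponentially close to $1$.

*Case $e^{i\theta_0}Z<0$.* The good side is $\theta>\theta_0$, and $J^{\pm1}$ is bounded on $H_{\theta_0}$. Replace $E_l$ by $E_l-cy^kE_j$. The new matrix is $\Phi'=\Phi J^{-1}$.

Then $\Phi'^{\pm1}$ is bounded on $H_{\theta_0}$ outside the thin sector. Inside the sector it is bounded because
$$\Phi'(\nu)=g^{-1}\Phi(e^{\pi i}\nu)^{-\mathsf t}\,GJ^{-1}.$$
The new Gram matrix is $J(-\nu)^{-\mathsf t}\,GJ^{-1}$. It tends to $1$ on $\ell_\theta$ for $\theta$ slightly below $\theta_0$. So the new basis is good there.

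*Case $e^{i\theta_0}Z>0$.* The good side is $\theta<\theta_0$, and $J(-\nu)^{\pm1}$ is bounded on $H_{\theta_0}$. Replace $E_j$ by $E_j-cy^{-k}E_l$, so that $\Phi'(\nu)=\Phi(\nu)J(-\nu)^{-\mathsf t}$.

The only bound not already known is near the ray opposite to $\ell_{\theta_0}$. It follows from
$$\Phi'(e^{\pi i}\nu)=g^{-1}\Phi(\nu)^{-\mathsf t}(J^{-1}G)^{\mathsf t}.$$
The new Gram matrix is $J^{-1}G\,J(-\nu)^{-\mathsf t}$. It tends to $1$ on $\ell_\theta$ for $\theta$ slightly above $\theta_0$.

In both cases the same new basis works at nearby points of the wall. Lemma 2 completes the proof. ∎

### 6.3. A first good basis

**Lemma 4.** *Some chamber has a good basis.*

*Proof.* Take $\theta=0$ and a generic $x$ near $t=0$, $\lambda=1$. Write $q\prec p$ if the sum of the components of $\omega(q)$ is less than that of $\omega(p)$. Since $\Lambda$ is large, $q\prec p$ implies $\operatorname{Re}(u_p-u_q)<0$.

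The polynomial $D_q^+(y)$ has constant term $1$ and leading coefficient $\pm1$. So every integral Laurent polynomial is congruent modulo $D_q^+$ to one whose exponents lie in a prescribed interval of length $\deg D_q^+$ with non-integral endpoints.

Apply this to the points $q\prec p$ in decreasing order. We obtain a basis
$$E_p\in B_p^++\sum_{q\prec p}\mathbb Z[y^{\pm1}]\,B_q^+$$
such that, for $q\ne p$, every exponent $k$ occurring in $E_p|_q$ satisfies
$$0<k+\operatorname{Im}(u_p-u_q)/2\pi<\deg D_q^+ .$$
Consider the unitriangular matrix
$$\Theta_{qp}(\nu)=e^{(u_p-u_q)\nu}\,E_p|_q/D_q^+ .$$
By these inequalities, it is bounded on $H_0$ outside the discs of (9). It tends to $1$ in both imaginary directions.

On the same region, Stirling's formula and the reflection formula give
$$(z/2\pi)^{1/2}z^{w\nu}\Gamma(1+w\nu)\sim(w\lambda)^{1/2}(w\lambda/e)^{w\nu}\cdot\begin{cases}1,&w>0,\\(1-y^{-w})^{-1},&w<0.\end{cases}$$
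Hence, in the fixed point basis,
$$\Phi=W\cdot\operatorname{diag}\big(e(T_qX)^{1/2}+o(1)\big)\cdot\Theta .$$
The bound (9) holds for $\lambda$ near $1$ by homogeneity. So $\Phi^{\pm1}$ is bounded outside the discs, and also inside them by the maximum principle. This is (G2).

By (6),
$$G=\Theta(-\nu)^{\mathsf t}\operatorname{diag}\big(D_q^+(y^{-1})/D_q^-(y)\big)\,\Theta(\nu).$$
On $\ell_0$ we have $y\to\infty$, so all three factors tend to $1$. This is (G1).

The argument applies to all nearby $x$, and the first step of the proof of Lemma 2 extends it to nearby $\theta$. Lemma 2 now applies. ∎

## 7. Proof of Theorem C

At $\lambda=0$ the algebra is semisimple for generic $t\in\mathbb D$, by Theorem B and the divisor equation. At such points the eigenvalues of $\mathsf E\star$ are local coordinates [Du]. So we can fix $t$ such that these eigenvalues $v_j(\lambda)$ satisfy
$$\operatorname{Im}v_1(0)>\dots>\operatorname{Im}v_N(0).$$
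For small $\lambda$, the $v_j$ and the matrix $\Psi(\lambda)$ of normalized idempotents are holomorphic.

Put $\zeta=1/z$. At fixed $\nu$, equation (10) becomes
$$\frac{d\mathcal Y}{d\zeta}=\Big(-\mathsf E\star\big|_{\lambda=\nu/\zeta}+\frac\mu\zeta\Big)\mathcal Y. \tag{14}$$
Let
$$h_j(\nu,\zeta)=v_j(0)\zeta+v_j'(0)\,\nu\log\zeta+O(\nu^2/\zeta)$$
be the termwise primitive of $v_j(\nu/\zeta)$ with respect to $\zeta$.

**Lemma 5.** *There are $\eta,C_0>0$ and a fundamental solution $\mathcal Y(\nu,\zeta)$ of (14), holomorphic in $\nu$, such that*
$$\mathcal Y=\big(\Psi(\nu/\zeta)+O(1/\zeta)\big)\operatorname{diag}(e^{-h_j})$$
*uniformly for $\nu\in\mathbb C$, $|\arg\zeta|\le\pi/2+\eta$ and $|\zeta|\ge C_0(1+|\nu|)$.*

*Proof.* The operator $\mu+\lambda\partial_\lambda$ is compatible with the Poincaré pairing. So $\Psi^{-1}(\mu+\lambda\partial_\lambda)\Psi$ has zero diagonal. It therefore equals $[v,\Upsilon]$ for some holomorphic $\Upsilon(\lambda)$, where $v=\operatorname{diag}(v_j)$.

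The gauge transformation $\Psi(1+\Upsilon/\zeta)$ turns the coefficient matrix of (14) into $-v+B$. Here $B=O(\zeta^{-2})$, uniformly for small $\nu/\zeta$. We seek the $l$-th solution in the form $e^{-h_l}\xi$, where
$$\xi_j(\zeta)=\delta_{jl}-\int_\zeta^\infty e^{(h_j-h_l)(\zeta')-(h_j-h_l)(\zeta)}(B\xi)_j(\zeta')\,d\zeta'.$$
Integrate along a half-line in one of the directions $e^{\pm i(\pi/2-2\eta)}$. For small $\eta$ and small $\nu/\zeta'$, the sign can be chosen, depending only on $(j,l)$, so that the exponential has modulus at most $1$.

The sector $|\arg(\zeta-b)|\le\pi/2+2\eta$ is stable under translation in both directions. For real $b\gg1+|\nu|$, the integral operator has norm $O(1/b)$ on bounded holomorphic functions on this sector. So there is a unique solution. It is holomorphic in $\nu$ and satisfies $\xi_j=\delta_{jl}+O(1/b)$.

Solutions for different $b$ agree by uniqueness. Taking $b$ to be a small fixed multiple of $|\zeta|$ gives the estimate. ∎

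Lift a short segment $\{t\}\times(0,\lambda_0)$, with $\log\lambda$ real and $\lambda_0<1/(2C_0)$, to $\mathcal B$. By (12),
$$\partial_\lambda(u_l-u_j)=-\lambda^{-2}(v_l-v_j).$$
So $\operatorname{Im}(u_l-u_j)$ is strictly monotone on the segment for $j\neq l$. Hence some subinterval $I$, with $\theta=0$, lies in a chamber. By Lemmas 3 and 4, this chamber has a good basis $E_1,\dots,E_N$.

The sections $\mathfrak s(E_l)$ solve (14). Therefore
$$(\mathfrak s(E_1),\dots,\mathfrak s(E_N))=\mathcal Y(\nu,\zeta)\,\Pi(\nu)$$
for an entire matrix function $\Pi$.

**The matrix $\Pi$ is diagonal.** For $\lambda\in I$ and $\nu\in H_0$, the point $\zeta=\nu/\lambda$ lies in the range of Lemma 5. By (G2), the function $\Pi_{jl}(\nu)e^{u_l\nu-h_j}$ is bounded on $H_0$.

By (12), $b_j(\nu)=h_j(\nu,\nu/\lambda)-u_j(\lambda)\nu$ does not depend on $\lambda$. So
$$\Pi_{jl}(\nu)\,e^{-b_j(\nu)}\,e^{(u_l-u_j)(\lambda)\,\nu}$$
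is bounded on $H_0$ for each $\lambda\in I$.

Let $j\ne l$ and use two values of $\lambda$. We obtain a bounded holomorphic function $\varphi$ on $\operatorname{Re}\nu\ge1$ such that $e^{\kappa\nu}\varphi$ is also bounded, with $\operatorname{Im}\kappa\ne0$. Thus $\varphi(1+is)$ decays exponentially in one direction. But a nonzero bounded holomorphic function on a half-plane satisfies
$$\int_{\mathbb R}\frac{\log|\varphi(1+is)|}{1+s^2}\,ds>-\infty .$$
Hence $\varphi=0$, and $\Pi_{jl}=0$.

**The basis is exceptional.** By (11),
$$\chi_T(E_j,E_l)=\Pi_{jj}(-\nu)\,\Pi_{ll}(\nu)\,\big(\mathcal Y_j(-\nu,e^{\pi i}\zeta),\ \mathcal Y_l(\nu,\zeta)\big). \tag{15}$$
Fix $\nu$ and let $\zeta\to\infty$ with $\arg\zeta=-\pi/2$. The pairing on the right is bounded by a power of $|\zeta|$ times $e^{|\zeta|\operatorname{Im}(v_j(0)-v_l(0))}$. So $\chi_T(E_j,E_l)=0$ for $j>l$.

By unimodularity, each $\chi_T(E_j,E_j)$ is then a unit $\pm y^k$. By (G1) its constant term is $1$, so it equals $1$.

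**Specialization.** Set $\nu=0$, so that $\lambda=0$ and $y=1$. The $E_j$ become a $\mathbb Z$-basis of $K_0(X)$ with property 1. Letting $\zeta\to\infty$ in (15) gives $\Pi_{jj}(0)^2=1$. After changing signs, $\mathfrak s(E_j)=\mathcal Y_j(0,1/z)$. Lemma 5 now gives property 2.

This proves the theorem at one point, with phase $0$. When the point and the phase vary, the asymptotic basis changes by reorderings, signs, and mutations with respect to the pairing (11) [GGI, §§2, 4]. These operations preserve the lattice $\mathfrak s(K_0(X))$, and the ordered asymptotic basis remains exceptional. ∎
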